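# Round arcs in the nef cone of the square of a very general curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fulger and Murayama asked whether the square-zero class $af_1+(1+\frac g{a-1})f_2-\delta$ is nef on $C\times C$ for a very general curve $C$ of large genus $g$, and proved this for $a=2$. We prove it for every real $a>1$ once $g$ is large enough in terms of $a$. For each fixed $g\ge 27$ we prove it for all $a$ outside three short intervals and their mirror images. For every $g\ge3$, the boundary of the nef cone contains an open piece of a quadric cone.

## 1. Introduction

Let $C$ be a very general complex curve of genus $g$. Let $f_1,f_2,\delta$ be the classes of $\{\mathrm{pt}\}\times C$, of $C\times\{\mathrm{pt}\}$ and of the diagonal $\Delta$. For $a>1$ the class
$$D(a)=af_1+\Big(1+\frac g{a-1}\Big)f_2-\delta$$
has square zero. Fulger and Murayama [FM, Question 1.3] ask whether it is nef for large $g$.

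**Previous results.**

- Vojta [V] and Rabindranath [Ra] showed that $D(a)+(g-1)(a-1)f_2$ is nef. Rabindranath deduced that the nef cone is not polyhedral.
- The symmetric class $D(1+\sqrt g)$ is nef when $g$ is a square, by Kouvidakis [K]. Ciliberto–Kouvidakis [CK] and Ross [Ro] derived its nefness for $g\ge10$ from Nagata's conjecture, which OpenAI proved in 2026 [O1]; see Tevelev's account [T].
- The main theorem of [FM] is that $D(2)$ is nef for $g\ne2$.

Up to symmetry, these results settle at most two values of $a$ in each genus $g\geq 3$. I know of no other settled cases.

**New results.** Put $\gamma=1/(a-1)$ and
$$D_\gamma=\gamma D(a)=(1+\gamma)f_1+(\gamma+g\gamma^2)f_2-\gamma\delta .$$
Exchanging the factors replaces $\gamma$ by $1/(g\gamma)$, so it suffices to consider $\gamma\ge g^{-1/2}$. Let $\rho_g=4/g$ for odd $g$ and $\rho_g=g^{-1/2}$ for even $g$.

**Theorem 1.** *For a very general curve of genus $g$, the class $D_\gamma$ is nef in each of the following cases.*

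- **(A)** *$\gamma\ge2$, and either $g\ge3$ is odd or $g\ge16$.*
- **(B)** *$2\le\gamma\le 5/2$ and $g\ge3$.*
- **(C)** *$g\ge27$, $\ g^{-1/2}\le\gamma\le 2-g^{-1/2}$ and $|\gamma-1|\ge\rho_g$.*

**Corollary 2.**

1. *For every real $a>1$, the class $D(a)$ is nef for all sufficiently large $g$.*
2. *For every $g\ge3$, the boundary of $\operatorname{Nef}(C\times C)$ contains a nonempty open subset of the cone $\{D^2=0\}$.*
3. *For $g\ge27$ and all $1<a\le1+\sqrt g$, the class $D(a)+\frac13f_2$ is nef.*

*Proof.* Parts 1 and 2 follow from the theorem, using [FM] when $\gamma=1$. For $g\ge27$, the only values $\gamma\ge g^{-1/2}$ not covered lie in
$$(1-\rho_g,1),\qquad(1,1+\rho_g),\qquad(2-g^{-1/2},2).\tag{1}$$
If $\gamma$ lies in one of these intervals $(\gamma_1,\gamma_2)$, then $D_\gamma+g(\gamma-\gamma_1)(\gamma_2-\gamma)f_2$ is a convex combination of $D_{\gamma_1}$ and $D_{\gamma_2}$. The added coefficient is at most $1/4$, and $\gamma>3/4$. This gives part 3. ∎

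Exact nefness in the intervals (1) is not proved here. I also do not treat classes with a positive coefficient of $\delta$.

**Method.** Section 3 degenerates $C$ along a metric graph whose edge lengths may depend on $\gamma$. This reduces nefness to inequalities for weighted points on $\mathbb P^1\times\mathbb P^1$, and extends the nodal degeneration of [CK, Ro, FM]. Section 2 provides such inequalities, and Section 4 deduces (A) and (B). Part (C) also needs a Nagata-type theorem for a fixed number of points and a whole interval of polarizations. The eventual maximality theorem of [O2] concerns a fixed polarization, so we prove the required statement in Section 5, building on the method of [O1, T].

Throughout, $K=\mathbb C((\tau^{\mathbb R}))$ is the field of Hahn series. It is algebraically closed and spherically complete, with value group $\mathbb R$ and residue field $\mathbb C$. The *reduction* of a nonzero polynomial or function is taken after scaling it to have valuation $0$.

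## 2. Weighted points on $\mathbb P^1\times\mathbb P^1$

Use coordinates $(u,t)$. A divisor of bidegree $(A,B)$ has degree $A$ in $u$ and degree $B$ in $t$. A *fibre* is a curve $t=\text{const}$.

For a point $z$ and $\lambda\ge0$, expand a local equation of an effective divisor $P$ as $\sum c_{ij}u'^it'^j$, where $u',t'$ are local parameters at $z$ on the two factors. Put
$$\nu^z_\lambda(P)=\min\{\lambda i+j: c_{ij}\ne0\}.$$
This is additive in $P$ and independent of the parameters.

A *weight* is a finite formal sum $\Omega=\sum m_i[\lambda_i]$ with $m_i,\lambda_i\ge0$. Set
$$\nu^z_\Omega=\sum_i m_i\nu^z_{\lambda_i},\qquad |\Omega|=\tfrac12\sum_{i,j}m_im_j\min(\lambda_i,\lambda_j).$$
A list $(\Omega_1,\dots,\Omega_n)$ is *balanced at* distinct points $z_1,\dots,z_n$ if every effective $P$ of bidegree $(A,B)$ satisfies
$$\sum_i\nu^{z_i}_{\Omega_i}(P)\le B+A\sum_i|\Omega_i|.\tag{2}$$
It is *balanced* if this holds at very general complex points. We write $\Omega^n$ for $n$ copies of $\Omega$.

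For fixed $(A,B)$ there are finitely many possible Newton polygons. Hence the configurations at which (2) fails in that bidegree form a Zariski closed set defined over $\mathbb C$. So a list that is balanced at one $K$-point of an irreducible complex family of configurations is balanced at its very general member.

**Lemma 3.**

1. *If $(\Omega_1,\dots,\Omega_n,[\lambda])$ and $(\Omega'_1,\dots,\Omega'_m,[\lambda])$ are balanced, so is $(\Omega_1,\dots,\Omega_n,\Omega'_1,\dots,\Omega'_m)$.*
2. *If $([1],\Omega^g)$ is balanced, then $\Omega^{2g}$ is balanced at $g$ very general symmetric pairs $(x_i,y_i),(y_i,x_i)$.*
3. *For a positive integer $r$, an entry $\omega[r]$ of a balanced list may be replaced by $r$ entries $\omega[1]$.*

*Proof.* 1. Put the entry $[\lambda]$ at $(0,0)$ in the first list and at $(\infty,\infty)$ in the second. Put the other entries at very general points $z_i$ and $(u'_j,t'_j)$. We test the combined list at the $K$-points $z_i$ and $(\tau^\lambda u'_j,\tau t'_j)$.

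Given $P=\sum c_{ij}u^it^j$ over $K$, let $P_0$ and $P_1$ be the reductions of $P(u,t)$ and $P(\tau^\lambda u,\tau t)$. Their monomials minimize $\operatorname{val}c_{ij}$ and $\operatorname{val}c_{ij}+\lambda i+j$ respectively. So $\lambda i+j$ is at least as large on every monomial of $P_0$ as on every monomial of $P_1$. That is,
$$\nu_\lambda^{(0,0)}(P_0)+\nu_\lambda^{(\infty,\infty)}(P_1)\ge\lambda A+B.$$
The values $\nu$ at the other points do not decrease under reduction. Adding (2) for $P_0$ and for $P_1$ gives (2) for $P$.

2. The automorphism $u\mapsto\tau/u$ carries the pairs $(\tau x_i,y_i),(y_i,\tau x_i)$ to a configuration of the kind just used, with $\lambda=1$.

3. Put $\omega[r]$ at $(0,0)$, and replace that point by $(0,\tau),\dots,(0,r\tau)$. If $P$ has multiplicities $m_l$ there, its coefficient of $u^i$ is divisible by $\prod_l(t-l\tau)^{\max(m_l-i,0)}$. Its reduction therefore has $\nu_r^{(0,0)}\ge\sum m_l$. Finally, $|\omega[r]|=r\,|\omega[1]|$. ∎

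We call the operation in part 1 *gluing*.

**Lemma 4.** *Suppose that $\lambda=(\lambda_1,\lambda_2,\lambda_3)\in\mathbb R_{\geq0}^3$ satisfies the weak triangle inequalities. Suppose also that $\|\lambda-k\|_1\ge1$ for every $k\in\mathbb Z^3$ with odd sum. Then $([\lambda_1],[\lambda_2],[\lambda_3])$ is balanced.*

The second hypothesis holds whenever some sum $\lambda_1\pm\lambda_2\pm\lambda_3$ is an even integer. The lemma is a form of semistability for rank two parabolic bundles; the same lattice condition appears in [MP].

*Proof.* Use the points $(0,0),(1,1),(\infty,\infty)$. The hypotheses define a locally finite union of rational polytopes, so by continuity we may assume $\lambda\in\frac1N\mathbb Z^3$. Suppose that an irreducible $P$ violates (2). Fibres satisfy (2), so $A\ge1$.

Pull back by the Fermat cover of the $t$-line. It is Galois of degree $N^2$, with ramification index $N$ over $0,1,\infty$. Over each preimage of the $i$-th branch point, perform $N\lambda_i$ successive elementary transformations centred on the corresponding section $u=0,1$ or $\infty$.

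An elementary transformation at a point of multiplicity $m$ changes the self-intersection by $A^2-2Am$. The multiplicities along each chain sum to $N\nu_{\lambda_i}(P)$. So the transform $P'$ satisfies
$$P'^2=2N^2A\Big(B+\tfrac A2\sum\lambda_i-\sum\nu_{\lambda_i}(P)\Big)<0.$$
A complex geometrically ruled surface has at most one negative curve, and that curve is a section [H, V.2.20–2.21]. The divisor $P'$ is reduced, and the Galois group permutes its components transitively. Hence $A=1$, and $P$ is the graph of a map $\phi$ of degree $B$.

If $B=0$, then (2) follows from the triangle inequalities. Otherwise let $k_i$ be the local degree of $\phi$ at the $i$-th point if $P$ passes through that point, and $k_i=0$ if not. Then
$$\sum\nu_{\lambda_i}(P)=\sum\min(k_i,\lambda_i)=\tfrac12\Big(\sum k_i+\sum\lambda_i-\|k-\lambda\|_1\Big).$$
Riemann–Hurwitz gives $\sum k_i\le2B+1$, and in case of equality $\|k-\lambda\|_1\ge1$. So (2) holds, a contradiction. ∎

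**Lemma 5.** *Let $\Omega=(1-c)[\lambda_1]+c[\lambda_2]$ with $0\le c\le1$ and $\lambda_1\le\lambda_2$. Define its mean and defect by*
$$\mu=(1-c)\lambda_1+c\lambda_2,\qquad\varepsilon=c(1-c)(\lambda_2-\lambda_1).$$
*Then $2|\Omega|=\mu-\varepsilon$, and $(\Omega,[\mu],[\varepsilon])$ is balanced.*

*Proof.* The identity is a direct calculation, and shows that $|\Omega|+|[\mu]|+|[\varepsilon]|=\mu$. If $\varepsilon=0$, apply Lemma 4. Otherwise put the three weights at $(0,0),(\infty,\infty),(1,1)$. The exponents of $P=\sum u^ip_i(t)$ lie in the triangle
$$\lambda_1i+j\ge\nu^{(0,0)}_{\lambda_1}(P),\qquad\lambda_2i+j\ge\nu^{(0,0)}_{\lambda_2}(P),\qquad\mu i+j\le \mu A+B-\nu^{(\infty,\infty)}_\mu(P).$$
Its longest chord in the $j$-direction has length
$$J=\mu A+B-\nu_\mu^{(\infty,\infty)}(P)-\nu_\Omega^{(0,0)}(P),$$
and its projection to the $i$-axis has length $J/\varepsilon$.

Let $j_0=\min_i\operatorname{ord}_{t=1}p_i$. The exponents of each nonzero $p_i$ span an interval of length at least $j_0$. So the indices $i$ with $p_i\ne0$ lie in an interval of length $(J-j_0)/\varepsilon$. The coefficient of $(t-1)^{j_0}$ in $P$ therefore vanishes at $u=1$ to order at most $(J-j_0)/\varepsilon$. Thus $\nu^{(1,1)}_\varepsilon(P)\le J$, which is (2). ∎

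The last paragraph is the triangle estimate in the proof of Nagata's conjecture; compare [T, §2].

Gluing two copies of Lemma 5 shows that $([\mu],[\mu],\Omega,\Omega)$ is balanced. One more gluing gives the following.

**Corollary 6.** *With $\Omega$ and $\mu$ as in Lemma 5, a balanced list containing $[\mu]$ remains balanced when two copies of $\Omega$ are appended.*

## 3. Degeneration along a metric graph

A *ladder* of genus $g$ is a metric graph without bridges, built as follows. Take two copies of a finite tree, possibly a single point. Add $g+1$ edges, called *rungs*, each joining some vertex $v$ to its copy $\bar v$. The other edges are *rails*. Write $\bar e$ for the copy of a rail $e$, and put $\bar e=e$ for a rung. The lengths $\ell_e$ and $\ell_{\bar e}$ need not agree.

The *rose* has one vertex $v=\bar v$ and $g$ loops of length one, which we count as rungs.

If $\eta$ is the direction of $e$ at $v$, let $\bar\eta$ be the corresponding direction of $\bar e$ at $\bar v$. For a rung, this is the direction at its other end.

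Regard lengths as resistances. Let $R_e$ be the effective resistance between the ends of $e$ after $e$ is deleted, and put $\kappa_e=\ell_e/(\ell_e+R_e)$. Foster's identity [Fo] states that $\sum_e\kappa_e=g$.

Fix $\gamma>0$. Write $z_e=\gamma\kappa_e-\kappa_{\bar e}=n_e+c_e$ with $n_e\in\mathbb Z$ and $0\le c_e<1$. Define
$$\Omega_e=(1-c_e)\Big[\frac{\kappa_{\bar e}+n_e}{\kappa_e}\Big]+c_e\Big[\frac{\kappa_{\bar e}+n_e+1}{\kappa_e}\Big].$$
This has mean $\gamma$ and defect $\varepsilon_e=c_e(1-c_e)/\kappa_e$. It equals $[\gamma]$ when $z_e$ is an integer. For a loop of the rose it is
$$\Omega^\circ=(1-\{\gamma\})\big[\lfloor\gamma\rfloor\big]+\{\gamma\}\big[\lfloor\gamma\rfloor+1\big],$$
where $\{\gamma\}$ is the fractional part.

**Proposition 7.** *The class $D_\gamma$ is nef for a very general curve of genus $g$ under either of the following hypotheses.*

1. *There is a ladder of genus $g$ with all $z_e\ge0$, such that $(\Omega_e)_{e\ni v}$ is balanced for every vertex $v$.*
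2. *The list $([1],(\Omega^\circ)^g)$ is balanced.*

*Proof.* Let $G$ be the ladder in case 1 and the rose in case 2.

**Step 1: a section on every curve.** Suppose that $D_\gamma\cdot Z<0$ for a curve $Z\subset C\times C$. Since $\operatorname{End}J(C)=\mathbb Z$, we have $\mathcal O(Z)=(L_1\boxtimes L_2)(-k\Delta)$. The identity
$$D_\gamma\cdot Z=Z\cdot f_1+g\gamma^2Z\cdot f_2-2g\gamma k$$
shows that $k>0$.

For any $o\in C$ and any line bundle $L$, the class $(\deg L+g)o-L$ is effective. Replace $Z$ by a large multiple and add $g$ suitable fibres of each projection. We obtain integers $n_1,n_2,k>0$ with
$$g\gamma^2n_1+n_2<(1+2g\gamma+g\gamma^2)k,\tag{3}$$
and a nonzero $f\in H^0(n_1o)\otimes H^0(n_2o)$ vanishing to order at least $k$ along $\Delta$.

For each of the countably many triples $(n_1,n_2,k)$, the existence of such an $f$ is a closed condition on $\mathcal M_{g,1}$. Since $(C,o)$ can be taken very general, such an $f$ exists for every pointed curve of genus $g$, also over $K$.

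Now take $C$ over $K$, with a semistable model whose metric dual graph is $G$. Require the normalized components $C_v$ to be copies of $\mathbb P^1$, with the nodes at very general positions. Such a curve exists because every metrized complex of curves lifts [ABBR, Theorem 3.24]. Choose $o$ reducing to a smooth point $\bar o$ of a component $C_{v_0}$.

**Step 2: the valuation of $f$ on $G\times G$.** We use the slope formula [BPR, Theorem 5.15] in the following form. Each $p\in G$ gives a valuation $\operatorname{val}_p$ of $K(C)$ with residue curve $C_p\cong\mathbb P^1$. The directions of $G$ at $p$ correspond to marked points of $C_p$. For $0\neq\phi\in H^0(no)$, the function $p\mapsto\operatorname{val}_p\phi$ is continuous and piecewise affine. Its outgoing slopes at $p$ are the orders of the reduction of $\phi$ at the marked points. That reduction has no poles at unmarked points, apart from a pole of order at most $n$ at $\bar o$ when $p=v_0$.

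Let $U(p,q)$ be the value of $f$ under the tensor product of $\operatorname{val}_p$ and $\operatorname{val}_q$. Let $f_{p,q}$ be its reduction, a nonzero rational function on $C_p\times C_q$. For directions $\xi$ at $p$ and $\eta$ at $q$, and small $x,y\ge0$, we have
$$U(p+x\xi,q+y\eta)=U(p,q)+\min(ix+jy),\tag{4}$$
where $(i,j)$ runs over the exponents of the Laurent expansion of $f_{p,q}$ at $(\xi,\eta)$.

To see this, choose an orthonormal basis $(\phi_i)$ of $H^0(n_1o)$ at $p$ whose reductions have distinct orders $i$ at $\xi$. For small $x$, the valuation of $\phi_i$ at $p+x\xi$ is $ix$. The slopes are still distinct there, so the basis remains orthogonal. Choose $(\psi_j)$ likewise at $q$, and write $f=\sum c_{ij}\phi_i\otimes\psi_j$. The left side of (4) is then $\min(\operatorname{val}c_{ij}+ix+jy)$, which proves (4). In particular $U$ is continuous and piecewise affine.

The function $f_{p,p}$ vanishes to order at least $k$ on the diagonal of $C_p\times C_p$. Indeed, over the smooth locus of a model containing $C_p$, the divisor $k\Delta$ is flat over the valuation ring.

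Let $s_\xi$ and $\sigma_\eta$ be the orders of $f_{p,q}$ along $\{\xi\}\times C_q$ and $C_p\times\{\eta\}$. They are the outgoing slopes of $U$ in the two variables. Modify $\operatorname{div}f_{p,q}$ as follows:

- remove all these lines;
- add $n_1(\{\bar o\}\times C_q)$ if $p=v_0$, and $n_2(C_p\times\{\bar o\})$ if $q=v_0$;
- subtract $k$ times the diagonal if $p=q$.

The result is an effective divisor $P_{p,q}$ of bidegree
$$A_{p,q}=n_1\mathbf 1_{p=v_0}-k\mathbf 1_{p=q}-\sum_\xi s_\xi,\qquad B_{p,q}=n_2\mathbf 1_{q=v_0}-k\mathbf 1_{p=q}-\sum_\eta\sigma_\eta.\tag{5}$$
In particular, $U$ is concave along each edge in each variable separately. The outgoing slopes of $U(\cdot,q)$, summed over all points, total zero. Thus $\sum_pA_{p,q}=n_1-k$, and
$$0\le A_{p,q}\le n_1-k.\tag{6}$$

**Step 3: an upper bound from the vertices.** For a direction $\eta$ of an edge $e$ at a vertex $v$, work at $(p,q)=(\bar v,v)$ and put
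$$S_\eta=\nu_{\Omega_e}^{(\bar\eta,\eta)}(P_{\bar v,v})+\gamma s_{\bar\eta}+\sigma_\eta .$$
Let $S$ be the sum of all the $S_\eta$. Let $\beta_v$ be the sum of $|\Omega_e|$ over the directions at $v$.

Inequality (2) holds at the points $(\bar\eta,\eta)$ of $C_{\bar v}\times C_v$. In case 1 these points are very general, and in case 2 we use Lemma 3(2). Applying (2) to a line $u=\text{const}$ through one of them gives $\beta_v\ge\gamma$. With $\Sigma=\sum_e\varepsilon_e$, Lemma 5 gives
$$\sum_v(\beta_v-\gamma)=\gamma(g-1)-\Sigma .$$
Let $m$ be the number of rungs, so $m=g+1$ in case 1 and $m=g$ in case 2. Apply (2) to each $P_{\bar v,v}$ and use (5) and (6). The terms $B_{\bar v,v}$ cancel, and we obtain
$$S\le(n_1-k)\big(\gamma(g-1)-\Sigma\big)+\gamma n_1+n_2-k(1+\gamma)(g+1-m).\tag{7}$$

**Step 4: a lower bound from the edges.** Fix an edge $e$ from $v$ to $v'$, parametrized by $y\in[0,\ell_e]$. Send a current $I=\kappa_e/\ell_e$ along $e$ from $v'$ to $v$, and let it return through the electrical network $G\setminus e$. Integrating the current gives a map $h:G\to\mathbb R/\mathbb Z$, which we normalize by $h(\bar v)=0$.

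If $e$ is a rail, then $\{e,\bar e\}$ is a cut, so all the current passes through $\bar e$. The images of $\bar v,\bar v',v',v$ are then distinct and occur in this cyclic order. In every case, $h$ maps $\bar e$ with slope $I$ onto the arc $[0,\kappa_{\bar e}]$. By the maximum principle, an interior point of $e$ or $\bar e$ is the only point of its level set.

At a level $s$ containing no vertex, set
$$\Phi(s,y)=\sum_{h(p)=s}\frac{|h'(p)|}I\,U(p,y).$$
By Kirchhoff's law, $\Phi$ extends continuously to all levels. For $N\in\{n_e,n_e+1\}$, put
$$\lambda=\frac{\kappa_{\bar e}+N}{\kappa_e},\qquad\Psi(y)=\Phi(I\lambda y,y).$$
This path starts at $(\bar v,v)$ and ends at $(\bar v',v')$. By (4), the inward derivative of $\Psi$ at either end is the corresponding quantity $\nu_\lambda^{(\bar\eta,\eta)}(P)+\lambda s_{\bar\eta}+\sigma_\eta$.

We now bound the jump of $\Psi'$ at an interior point $q$ of $e$. Assume first that $\lambda>0$. Let $p$ be a point of the corresponding level set. Write $f_{p,q}=\sum_j\phi_j(u)t^j$, where $t=0$ and $t=\infty$ are the forward and backward directions at $q$. Fix $j$ with $\phi_j\ne0$.

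Consider a direction $\xi$ at $p$ carrying a fraction $c_\xi>0$ of the current. The point of the level set in that direction moves with speed $\lambda/c_\xi$. By (4), it contributes at most $\lambda\operatorname{ord}_\xi\phi_j\pm c_\xi j$ to the jump. The sign is $+$ if $h$ increases along $\xi$ and $-$ otherwise, so the terms $\pm c_\xi j$ cancel by Kirchhoff's law.

The orders of $\phi_j$ at all the marked points sum to at most $n_1\mathbf 1_{p=v_0}$, and $\operatorname{ord}_\xi\phi_j\ge s_\xi$. So $p$ contributes at most
$$\lambda\Big(n_1\mathbf 1_{p=v_0}-\sum_{c_\xi=0}s_\xi\Big).$$
An edge without current lies within one level, and its two end slopes have nonnegative sum by concavity. Therefore the jump is at most $\lambda n_1$ at the level of $v_0$, and at most $0$ at other levels.

There is a better bound when the level set is $\{q\}$. In that case $f_{q,q}$ is a Laurent polynomial divisible by $(u-t)^k$, and the two points move in opposite directions. The jump is the minimum minus the maximum of $j-\lambda i$ over the exponents of $f_{q,q}$. This is at most $-k(1+\lambda)$.

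Next we count these events for $0<y<\ell_e$.

- The level $I\lambda y$ runs through $(0,\kappa_{\bar e}+N)$, and $h(v_0)$ has a representative in $[\kappa_{\bar e},1]$. So the level of $v_0$ is crossed $N$ times.
- For a rung, $I\lambda y-h(y)$ runs through $(-\kappa_e,N+\kappa_e)$. So the diagonal is crossed $N+1$ times.
- For a rail, it runs through $(\theta-1,N-\theta')$, where $\theta,\theta'\in(0,1)$ are the lengths of the gaps between $h(e)$ and $h(\bar e)$. So the diagonal is crossed $N$ times.

The two inward derivatives of $\Psi$ sum to minus the total jump. Their sum is therefore at least
$$k(N+\mathbf 1_{e\text{ a rung}})(1+\lambda)-n_1N\lambda.\tag{8}$$
The case $\lambda=0$ occurs only for the rose, with $N=-1$. There (8) equals zero and $\Psi=U(v,\cdot)$ is concave, so the bound still holds.

Average (8) over $N=n_e$ and $N=n_e+1$ with weights $1-c_e$ and $c_e$. The averages of $N$, $\lambda$ and $N\lambda$ are $z_e$, $\gamma$ and $\gamma z_e+\varepsilon_e$. Foster's identity gives $\sum z_e=(\gamma-1)g$. Summing over the edges yields
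$$S\ge k\big((\gamma-1)g+m(1+\gamma)\big)-(n_1-k)\big(g\gamma(\gamma-1)+\Sigma\big).\tag{9}$$

When we compare (7) and (9), both $\Sigma$ and $m$ cancel. What remains is
$$0\le g\gamma^2n_1+n_2-(1+2g\gamma+g\gamma^2)k,$$
contradicting (3). ∎

## 4. Proof of Theorem 1(A) and (B)

The nef cone is closed, so we may assume that $x=\gamma-1$ exceeds $1$ and is not an integer. Put $n=\lfloor x\rfloor$ and $\sigma=1-n/x\in(0,\frac12)$.

Suppose a rung accounts for a fraction $\theta$ of the total effective conductance between its ends. We call $\theta$ its *share*. Then $\kappa_e=1-\theta$ and $z_e=x(1-\theta)>0$. A rung of share $\sigma$ therefore has weight $[\gamma]$, and rungs of equal share have equal weights. On a ladder with two vertices, any positive shares summing to $1$ can be realized.

**Odd $g\ge3$.** Take two vertices. Give two rungs share $\sigma$, and give the other $g-1$ rungs equal shares. The vertex list is $([\gamma]^2,\Omega^{g-1})$. It is balanced by Corollary 6, starting from $([\gamma]^2,\Omega^2)$.

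**Even $g\ge4$ and $\gamma<5/2$.** Here $\sigma<1/3$. Take two vertices, give three rungs share $\sigma$, and give the other $g-2$ rungs equal shares. The triple $(\gamma,\gamma,\gamma)$ satisfies Lemma 4. Indeed, its $\ell^1$-distance is at least $1$ from any nonconstant integer triple, and at least $3/2$ from any constant odd one. Corollary 6 applies again.

**Even $g\ge16$.** Let the tree be a star with five leaves. Each leaf gives an *arm*, consisting of two rails and three rungs at that leaf. At the centre put $g-14$ rungs, so that there are $g+1$ rungs in all.

Choose a small $\theta\in(0,\sigma)$, and put $\eta=(g-11)\theta$. The five arms and $g-16$ of the central rungs will each have conductance $\theta$. The other two central rungs will have conductances $1-\kappa_1$ and $1-\kappa_2$, where $\kappa_1+\kappa_2=1+\eta$. The total conductance between the central vertices is then $1$.

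To build an arm, put
$$M=\frac1{\theta(1-\theta)},\qquad\kappa=\frac{1-\sigma}{1+\gamma}.$$
Give its rails lengths $M\kappa$ and $M\gamma\kappa$, and give its three rungs combined resistance $M(\sigma-\theta)$. The arm then has resistance $M(1-\theta)=1/\theta$, as required. The rest of the graph has resistance $M\theta$ between the central vertices.

The rails therefore have $\kappa_e=\kappa$ and $\kappa_{\bar e}=\gamma\kappa$. Hence $z_e=0$ and $z_{\bar e}=(\gamma^2-1)\kappa=n$, so both rails have weight $[\gamma]$.

The three rungs of the arm have total share $1-\sigma+\theta>\sigma$. Give one of them share $\sigma$ and the other two equal shares. The list at each leaf vertex is then $([\gamma]^2,\Omega^2)$, which is balanced.

It remains to choose $\kappa_1$ and $\kappa_2$. The corresponding weights $\Omega_1,\Omega_2$ have defects
$$\varepsilon_i=\frac{\{x\kappa_i\}(1-\{x\kappa_i\})}{\kappa_i},$$
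which are continuous in $\kappa_i$. The difference $\varepsilon_1-\varepsilon_2$ vanishes when $\kappa_1=\kappa_2$. At $(\kappa_1,\kappa_2)=(2\eta,1-\eta)$ it tends to $n+\{x\}^2>1$ as $\eta\to0$.

Let $2j$ be the even integer nearest to $\gamma$, and let $d=|\gamma-2j|\le1$. For small $\theta$, the intermediate value theorem gives $\kappa_1,\kappa_2\in(0,1)$ with $\varepsilon_1-\varepsilon_2=d$. By Lemmas 4 and 5, the lists
$$(\Omega_1,[\gamma],[\varepsilon_1]),\quad(\Omega_2,[\gamma],[\varepsilon_2]),\quad([\varepsilon_1],[\varepsilon_2],[d]),\quad([d],[\gamma],[2j]),\quad([2j],[\gamma],[\gamma])$$
are balanced. They glue to $([\gamma]^5,\Omega_1,\Omega_2)$. Corollary 6 appends the remaining $g-16$ equal weights.

In all three cases, Proposition 7(1) shows that $D_\gamma$ is nef. ∎

## 5. A Nagata-type theorem for varying polarizations

On a geometrically ruled surface, let $F$ be the fibre class. Let $H$ be the rational class with $H\cdot F=1$ and $H^2=0$.

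**Theorem 8.** *Let $r\ge27$. On the blow-up of the Hirzebruch surface $\mathbb F_e$ at $r$ very general points, the square-zero class*
$$H+\frac{rw^2}2F-w\sum_{i=1}^rE_i$$
*is nef if $e=1$ and $r^{-1/2}\le w\le\frac12$, or if $e=0$ and $\frac4r\le w\le\frac12$.*

We use the following classes.

| $S$ | $R$ | choices of $\Gamma$ |
|---|---|---|
| $\mathbb F_1$ | $H+\frac12F$ | $4H+2F,\quad 3H+\frac52F,\quad 2H+3F$ |
| $\mathbb F_0$ | $H$ | $3H+3F,\quad 2H+3F$ |

On $\mathbb F_1$ these are a line in the plane, and the quartics with multiplicity $0$, $1$ or $2$ at the blown-up point.

In each case, general members $R\cong\mathbb P^1$ and $\Gamma'\in|\Gamma-R|$ are smooth irreducible curves meeting transversally in three points, and $\Gamma\cdot\Gamma'\ge8$. These three points impose independent conditions on $|\Gamma|$, because $H^1(S,\mathcal O(\Gamma'))=0$ and $\Gamma\cdot R\ge3$.

**Proposition 9.** *Let $\Gamma$ be as in the table, and let $L=\Gamma+cF$ with $c\ge0$. If $L^2=r\omega^2$ with $0<\omega\le1$, then $L-\omega\sum E_i$ is nef on the blow-up of $S$ at $r$ very general points.*

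*Proof.* By continuity we may assume that $c$ is rational. Set
$$\lambda_2=c\,F\cdot\Gamma,\qquad\lambda_1=\lambda_2+r\omega(1-\omega),\qquad\Lambda=\Gamma^2+\lambda_1+\lambda_2=r\omega .$$
Lemma 5, applied to $(1-\omega)[0]+\omega[r]$, shows that $(\omega[r],[\Lambda],[\lambda_1-\lambda_2])$ is balanced. Glue this to $([\lambda_1],[\lambda_2],[\lambda_1-\lambda_2])$ and use Lemma 3(3). We find that
$$\big([\lambda_1],[\lambda_2],[\Lambda],(\omega[1])^r\big)\ \text{ is balanced.}\tag{10}$$

Suppose that $D=L-\omega\sum E_i$ is negative on a curve $Z$. For small $\epsilon>0$, the class $D-\epsilon Z$ has positive square and positive degree on $F$. So it is big, and hence $D$ is big. There are therefore integers $k>0$ and $m>k\omega$ such that some member of $|kL|$ has multiplicity at least $m$ at $r$ very general points. By semicontinuity, the same holds at any $r$ points over any extension field. We shall contradict (10).

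**A degenerating curve.** Choose real numbers $\varphi_1,\varphi_2,\varphi_3$ with sum $d'=\Gamma\cdot\Gamma'$, such that $N_i=\varphi_i+\lambda_i$ is an integer for $i=1,2$. By moving integers between them, arrange that they differ by at most $1$. Then all $\varphi_i\ge2$, and their ratios are less than $2$.

Let $s_0$ be an equation of $R+\Gamma'$. For $i=1,2,3$, let $s_i\in H^0(\Gamma)$ be nonzero at the $i$-th node and vanish at the other two. Define $Y\subset S_K$ by
$$s_0+\sum_i\tau^{1/\varphi_i}s_i=0.$$
Near the $i$-th node, the critical value of this equation has valuation $1/\varphi_i$, since the error terms have valuation at least $2\min_j(1/\varphi_j)$. So $Y$ is smooth. It has a semistable model with special fibre $R\cup\Gamma'$ and edge lengths $1/\varphi_i$.

**The normal cone.** Choose $r$ distinct points in the total space of $\mathcal O_R(\Gamma)$, not lying over the nodes. Lift them to the total space of $\mathcal O_Y(\Gamma)$. The latter is the central fibre of the deformation of $S_K$ to the normal cone of $Y$. Extend the points to sections of that family over $K[[\epsilon]]$, and choose a nonzero element of $H^0(S_K,kL)[[\epsilon]]$ with multiplicity at least $m$ along them.

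Substitute $\epsilon z$ for a local equation of $Y$, and take the leading coefficient in $\epsilon$. This gives a nonzero
$$\psi=\sum_{j=0}^k\psi_jz^j,\qquad \psi_j\in H^0(Y,M_j),\qquad M_j=kL-j\Gamma,$$
with multiplicity at least $m$ at the lifted points. Only $j\le k$ occur, because $M_j\cdot F<0$ for $j>k$. Scale $\psi$ so that $\min_j\operatorname{val}_R\psi_j=0$. Its reduction $\bar\psi=\sum\bar\psi_jz^j$ along $R$ has multiplicity at least $m$ at the chosen points.

**Poles at the nodes.** Suppose $\bar\psi_j\ne0$, and let $v=\operatorname{val}_{\Gamma'}\psi_j$. The valuation of $\psi_j$ is concave along each edge. So at the $i$-th node, its reductions on $R$ and on $\Gamma'$ have orders at least $v\varphi_i$ and $-v\varphi_i$ respectively. The reduction on $\Gamma'$ has no other poles, so $-vd'\le M_j\cdot\Gamma'$. Hence $\bar\psi_j$ has order at least $-\varphi_i(M_j\cdot\Gamma')/d'$ at the $i$-th node.

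Choose a coordinate $t$ on $R$ with the nodes at $0,1,\infty$, and trivialize the line bundles over $\mathbb A^1$. Put $W=t^{N_1}(t-1)^{N_2}$ and $u=Wz$. Then $W^k\bar\psi=\sum p_j(t)u^j$, where $p_j=W^{k-j}\bar\psi_j$. Since $M_j=(k-j)\Gamma+kcF$, the pole bounds become
$$\operatorname{ord}_0p_j\ge(k-j)\lambda_1-kc_1,\qquad\operatorname{ord}_1p_j\ge(k-j)\lambda_2-kc_2,\qquad\deg p_j\le(k-j)\Lambda+kc_3.$$
Here $c_i=c\,\varphi_i(F\cdot\Gamma')/d'$ for $i=1,2$, and $c_1+c_2+c_3=c\,F\cdot\Gamma$.

**Separating the points.** Choose a polynomial $q(t)$ with
$$q\equiv0\bmod t^{\lceil\lambda_1\rceil},\qquad q\equiv1\bmod(t-1)^{\lceil\lambda_2\rceil},\qquad\deg q\le\lambda_1+\lambda_2+1\le\Lambda.$$
For a large integer $b$, the polynomial
$$P=t^b(t-1)^b\sum_jp_j(t)\,(u-q(t))^j$$
defines a divisor of bidegree $(k,3b)$. It satisfies
$$\nu_{\lambda_1}^{(0,0)}(P)\ge b+k(\lambda_1-c_1),\qquad\nu_{\lambda_2}^{(1,1)}(P)\ge b+k(\lambda_2-c_2),\qquad\nu_\Lambda^{(\infty,\infty)}(P)\ge b-kc_3.$$
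It also has multiplicity at least $m$ at $r$ further points. The coordinate changes did not depend on those points, so we may take them to be very general. Now (10) gives
$$r\omega m\le k\Big(\tfrac12\Gamma^2+c\,F\cdot\Gamma+\tfrac12r\omega^2\Big)=kr\omega^2,$$
contradicting $m>k\omega$. ∎

*Proof of Theorem 8.* For $\Gamma=mH+nF$, apply Proposition 9 with $\omega=mw$. It proves the theorem whenever $w\le1/m$ and $rw^2\ge2n/m$.

On $\mathbb F_1$, since $r\ge27$, the three choices of $\Gamma$ cover $[r^{-1/2},\frac14]$, $[\frac14,\frac13]$ and $[\frac13,\frac12]$.

On $\mathbb F_0$, the two choices cover $[\sqrt{2/r},\frac13]$ and $[\frac13,\frac12]$. Exchanging the rulings replaces $w$ by $2/(rw)$, which covers the rest. ∎

## 6. Proof of Theorem 1(C)

We need to know that certain elementary transformations produce very general points.

**Lemma 10.** *Perform elementary transformations of $\mathbb P^1\times\mathbb P^1$, ruled over the $t$-line, at very general points $(y_i,x_i)$ for $0\le i\le g$. Let $z'_i$ be the point where the transform of the line $u=y_i$ meets the fibre $t=x_i$. Then the resulting surface is $\mathbb F_e$, with $e\in\{0,1\}$ and $e\equiv g+1\pmod 2$, and the $z'_i$ are very general points on it.*

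*Proof.* Fix general $x_i$. Consider the moduli stack of ruled surfaces over $\mathbb P^1$ of the given parity, with one marked point over each $x_i$. It is smooth and irreducible, and its general member has underlying surface $\mathbb F_e$. It therefore suffices to show that varying the $y_i$ gives a surjective Kodaira–Spencer map $\mathbb C^{g+1}\to H^1(\mathbb P^1,\mathcal T)$. Here $\mathcal T$ is the sheaf of vector fields tangent to the fibres and vanishing at the marked points.

Near $x_i$, put $s=t-x_i$. The new fibre coordinate is $(u-y_i)/s$. So $\mathcal T$ has local basis
$$s^2\partial_u,\qquad(u-y_i)\partial_u,\qquad s^{-1}(u-y_i)^2\partial_u,$$
and $\chi(\mathcal T)=3-(g+1)$.

Enlarge $\mathcal T$ to a sheaf of vector spaces $\mathcal T'$ by allowing constant multiples of $\partial_u$ at each $x_i$. Then $\mathcal T'/\mathcal T=\mathbb C^{g+1}$ and $\chi(\mathcal T')=3$. The connecting homomorphism is the Kodaira–Spencer map, up to sign. It is therefore enough to prove that $h^0(\mathcal T')=3$.

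The global sections of $\mathcal T'$ are the fields
$$\Big(Q(u)+\sum_jb_j\frac{(u-y_j)^2}{t-x_j}\Big)\partial_u,\qquad\deg Q\le2,$$
that satisfy
$$\sum_{j\ne i}b_j\frac{(y_i-y_j)^2}{(x_i-x_j)^2}=0\quad\text{for every }i.$$
At $y=x$, the matrix of this system has zeros on the diagonal and ones elsewhere, so it is invertible. Hence it is invertible for general $y$, and all $b_j$ vanish. ∎

Now let $g$ and $\gamma$ be as in Theorem 1(C). By Proposition 7(2), it suffices to prove (2) for the list $([1],(\Omega^\circ)^g)$ and irreducible $P$. Fibres satisfy (2), so assume $A\ge1$.

Under an elementary transformation at a point of multiplicity $m$, the number $H\cdot P=P^2/2A$ increases by $A/2-m$. The transform has multiplicity $A-m$ at the centre of the inverse transformation. Initially $H\cdot P=B$.

If $\gamma<1$, put $w=\gamma$ and transform at the point carrying $[1]$. This gives $\mathbb F_1$ with $g$ very general points.

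If $\gamma>1$, put $w=\gamma-1$ and transform at all $g+1$ points. Here $2|\Omega^\circ|=1+w^2$ and $\nu_{\Omega^\circ}(P)=m_i+wm'_i$, where $m_i$ is the original multiplicity and $m_i'$ is the multiplicity of the transform at $z'_i$. The points $z'_1,\dots,z'_g$ are very general by Lemma 10.

In both cases, (2) becomes
$$\Big(H+\frac{gw^2}2F\Big)\cdot P'\ \ge\ w\sum_{i=1}^gm'_i,\tag{11}$$
where $P'$ is the transform and the $m'_i$ are its multiplicities at $g$ very general points.

If $w>1/2$, transform once more at these $g$ points. The operation is invertible, so it takes very general configurations to very general ones. By the formulas above, it turns (11) into the same inequality with $1-w$ in place of $w$. The outcome is:

| range of $\gamma$ | final $w$ | parity of $e$ |
|---|---|---|
| $[g^{-1/2},\frac12]$ | $\gamma$ | odd |
| $(\frac12,1-\rho_g]$ | $1-\gamma$ | that of $g+1$ |
| $[1+\rho_g,\frac32]$ | $\gamma-1$ | that of $g+1$ |
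| $(\frac32,2-g^{-1/2}]$ | $2-\gamma$ | odd |

In every row, Theorem 8 with $r=g$ gives (11). This completes the proof of Theorem 1. ∎
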